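\documentclass[12pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}\newcommand{\gk}{\mathfrak k}\newcommand{\gh}{\mathfrak h}
\newcommand{\cH}{\mathcal H}\newcommand{\cF}{\mathcal F}\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}\newcommand{\cG}{\mathcal G}\newcommand{\cS}{\mathcal S}
\newcommand{\UU}{\mathsf U}\newcommand{\Q}{\mathsf Q}
\newcommand{\hv}{h^\vee}\newcommand{\ep}{\epsilon}\newcommand{\Rc}{\check R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}

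\title{Level-$\ell$ structure of level-$0$ spin chains\\
and the Wess--Zumino--Witten model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take the integrable antiferromagnetic spin chain whose sites carry the
irreducible module with highest weight $\ell\varpi$, where $\varpi$ is a
cominuscule weight of a simple Lie algebra. The loop group acts on this
chain with level $0$. We prove that in the continuum limit this action and
the time evolution converge to those of the vacuum sector of the
level-$\ell$ Wess--Zumino--Witten model. The result holds for every $\ell$
in types $A$, $B$, $C$, $D$, $E_6$ and $E_7$. The ground state is obtained
as a limit $q\to1$ of traces of vertex operators. The level and the central
charge come from sum rules for the characters of the quantum affine algebra.
\end{abstract}

\section{Introduction}

This article deals with the passage from level $0$ to positive level which
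takes place in the continuum limit of a quantum spin chain. Let $G$ be a
compact, simple, simply connected Lie group, and let $\varpi$ be a
cominuscule fundamental weight. Place at each site of $\Z$ the irreducible
module with highest weight $\ell\varpi$. The rational $R$-matrix gives an
antiferromagnetic nearest-neighbour Hamiltonian $H$. This family includes
the Heisenberg chain, the higher spin chains of Takhtajan and Babujian,
Sutherland's $SU(n)$ chain and Reshetikhin's orthogonal chains. A smooth map
$g:\R\to G$, equal to $1$ outside a compact set, acts on the chain by
\[
U(g)=\bigotimes_{x\in\Z}g(x/L).
\]
This representation has no central term. We show that, as $L\to\infty$, it
splits into two chiral halves of level $\ell$. Precisely, we construct a
pure ground state $\Omega$ such that
\begin{multline}\label{main}
\lim_{L\to\infty}
\ip{\Omega}{U(g_0)e^{it_1LH}U(g_1)\cdots e^{it_nLH}U(g_n)\Omega}\\
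=\ip{\Omega_\infty}{U_\infty(g_0)e^{it_1H_\infty}U_\infty(g_1)\cdots
e^{it_nH_\infty}U_\infty(g_n)\Omega_\infty}.
\end{multline}
The right hand side refers to the vacuum sector
$V(\ell\Lambda_0)\otimes\overline{V(\ell\Lambda_0)}$ of the level-$\ell$
Wess--Zumino--Witten (WZW) model on the line.

Such a limit was predicted by Affleck and Haldane~\cite{Af,AH}. In higher
rank it is supported by Bethe ansatz computations of the central
charge~\cite{BR}. The same expectation led to the discovery that level-$1$
modules inherit a level-$0$ action from a spin chain~\cite{HHTBP}. Jimbo,
Kedem, Konno, Miwa and Petersen~\cite{JKKMP} studied the $q$-analogue of
that action by means of type-I vertex operators. They pointed to higher
levels, and to the relation with physical models, as matters still to be
understood. The same vertex operators give a second link between chains and
integrable modules: they identify one half of the \emph{anisotropic} chain
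with a level-$\ell$ module of the quantum affine
algebra~\cite{DFJMN,IIJMNT,JM}. There is a heuristic explanation, by a
conformal map, of why the same modules appear in both places~\cite{PT,CC}.
Our proof derives the continuum limit from the second link.

Rigorous constructions of current algebras from the lattice are known for
free fermions~\cite{OS}. For interacting chains, the closest results in the
literature concern the six-vertex model, whose height function converges to
the Gaussian free field~\cite{DKLM,ADHLM}. At the isotropic point this
describes the Cartan current for $G=SU(2)$ and $\ell=1$. Those proofs use
positivity and percolation estimates which are not available in higher rank
or at higher level. We do not use them. The formulas for the transfer matrix
and for the state, from which we start, are those
of~\cite{DFJMN,IIJMNT,JM}. The appearance of Blaschke products in
Section~\ref{sec:T} is parallel to the appearance of inner functions
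in~\cite{LW}. The new steps are the sum rules of Section~\ref{sec:sum} and
the derivation of the current algebra from them.

The text is arranged as follows. In Section~\ref{sec:T} we take $0<q<1$. We
show that the vertex operators are unitary, and that the spectral values of
the transfer matrix are finite Blaschke products. In Section~\ref{sec:sum}
we let $q\to1$. The variances of the weight and of the degree in a
level-$\ell$ module then determine the two-point functions of the spin and
of the energy density at large distances. They give the level $\ell$, and
the velocity and central charge
\begin{equation}\label{vc}
v=\frac{\pi}{\hv},\qquad c=\frac{\ell\dim G}{\ell+\hv},
\end{equation}
where $\hv$ is the dual Coxeter number. In Section~\ref{sec:cur} we deduce a
Ward identity and prove~\eqref{main} (Theorem~\ref{thm}). The facts we quote
about $R$-matrices and about the WZW model are stated in the two appendices.

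Three limitations should be mentioned. The theorem concerns the ground
states selected by a vanishing anisotropy, and we do not prove that there
are no others. We do not treat the primary fields. The types $E_8$, $F_4$
and $G_2$ have no cominuscule weight and are not covered.

Inner products are antilinear in the first argument. The letter $C$ denotes
positive constants which are independent of $L$, and of $q$ near $1$.

\section{Transfer Matrix}\label{sec:T}

\subsection{The Chain}

Let $\gk$ be the Lie algebra of $G$ and $\g$ its complexification, with
Cartan subalgebra $\gh$ and Weyl vector $\bar\rho$. The invariant form
$(\,,)$ gives the long roots square length $2$. Let $X\mapsto X^*$ be the
antilinear map equal to $-1$ on $\gk$, and set $\ip XY=(X^*,Y)$.

Let $\Sigma$ be the set of nodes of the untwisted affine Dynkin diagram
whose coefficient in $\delta$ is $1$. The diagram automorphisms in the
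extended affine Weyl group act simply transitively on $\Sigma$. This makes
$\Sigma$ an abelian group with neutral element $0$. We write $i+a$ for the
group law, $\bar a$ for the inverse, and $N=|\Sigma|$. The nodes $a\ne0$ of
$\Sigma$ are the cominuscule ones. Fix $\ell\ge1$, and let $W^a$ be the
irreducible module with highest weight $\ell\varpi_a$. Fix also
$r\in\Sigma\setminus\{0\}$ and set $W=W^r$.

The product $W\otimes W$ is multiplicity free. Let $\mathsf P_\lambda$ be
the projections onto its components. Two distinct components are called
adjacent if $\mathsf P_\lambda(X\otimes1)\mathsf P_{\lambda'}\ne0$ for some
$X\in\g$. The interaction is $h=\sum_\lambda h(\lambda)\mathsf P_\lambda$,
where $h(2\ell\varpi_r)=0$ and, for adjacent components,
\begin{equation}\label{ham}
h(\lambda)-h(\lambda')=\frac{2}{d_{\lambda\lambda'}},\qquad
d_{\lambda\lambda'}=\frac{(\lambda,\lambda+2\bar\rho)-(\lambda',\lambda'+2\bar\rho)}2 .
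\end{equation}
For spin $1/2$ this is $\vec S\cdot\vec S-1/4$. We write $h_x$ for $h$
acting on the sites $x,x+1$, and $X_x$ for $X\in\g$ acting on the site $x$.
A state $\omega$ of the quasi-local algebra is a \emph{ground state} if
$\omega(A^*[\sum_xh_x,A])\ge0$ for all local $A$.

\subsection{Vertex Operators}

Let $q=e^{-\ep}$ with $\ep>0$. Let $\UU=U_q'(\widehat\g)$, with generators
$e_m,f_m,t_m$ and $q_m=q^{(\alpha_m,\alpha_m)/2}$. We use
\[
\Delta(e_m)=e_m\otimes1+t_m\otimes e_m,\quad
\Delta(f_m)=f_m\otimes t_m^{-1}+1\otimes f_m,\quad
e_m^*=f_mt_m,\quad t_m^*=t_m .
\]
Then $\Delta$ is a $*$-homomorphism. Let $\UU_{(i)}$ be the subalgebra
obtained by omitting the node $i$. Each $W^a$ deforms to a unitary
$\UU$-module (Appendix~\ref{app:R}). We write $W^a_\theta$ for the module in
which $e_0,f_0$ are replaced by $ze_0,z^{-1}f_0$, where $z=e^{i\ep\theta}$.
Real $\theta$ lives on a circle of length $\Pi=2\pi/\ep$, and $|\theta|$
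means the distance to $0$ on that circle.

For $i\in\Sigma$ let $V_i$ be the integrable module with highest weight
$\ell\Lambda_i$ and highest weight vector $u_i$. It is unitary. Let $\cH_i$
be its Hilbert completion, let $\widehat V_i$ be the product of its weight
spaces, and put $\cH=\bigoplus_i\cH_i$. Let $D\ge0$ be the degree operator,
with $Du_i=0$. Let $\varrho=\bigoplus_i\varrho_i$, where $\varrho_i$ is the
multiple of $q^{2\hv D-2\bar\rho}$ with trace $1$ on $\cH_i$. Thus
$\varrho e_m=q_m^{-2}e_m\varrho$.

Up to a scalar there is a unique intertwiner
$\Phi^*:V_i\otimes W^a\to\widehat V_{i+a}$. Let $\Phi$ be its formal
adjoint. Let $w$ run over an orthonormal weight basis of $W^a$, and put
\[
\Phi_w^*u=\Phi^*(u\otimes w),\qquad
\bar\Phi_w=\varrho^{1/2}\Phi_w^*\varrho^{-1/2},\qquad
\bar\Phi_w^*=\varrho^{-1/2}\Phi_w\varrho^{1/2}.
\]
For each $m$, our spaces are orthogonal sums of finite-dimensional modules
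for $e_m,f_m,t_m$. Hence products and adjoints of bounded intertwiners are
intertwiners.

\begin{prop}\label{unit}
With a suitable normalization, $\Phi^*$ is a unitary operator
$\cH\otimes W^a\to\cH$. The $\bar\Phi_w^*$ are then the components of a
unitary intertwiner $\cH\otimes W^{\bar a}\to\cH$. For $u\in V_i$, the
series $z^D\Phi_w^*u$ converges in norm when $|z|<q^{-1}$.
\end{prop}

\begin{proof}
For $y=e_m$ or $e_m^*$ we have $y\Phi^*_w=\Phi^*_wy+\Phi^*_{yw}t_m$.
Conjugate this relation by $\varrho^{1/2}$. We find that the $\bar\Phi_w$
are the components of an intertwiner $V_i\to\widehat V_{i+a}\otimes\bar W$.
Here $\bar W$ is the dual space of $W^a$, on which $e_m$ and $e_m^*$ act by
the transposes of $-q_mt_m^{-1}e_m$ and $-q_m^{-1}t_m^{-1}e_m^*$. These
matrices are real and mutually adjoint, and have the correct limit at $q=1$.
Hence $\bar W\simeq W^{\bar a}$.

Up to a constant factor, $\|z^D\Phi_w^*u_i\|^2$ is the two-point function
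\[
\ip{u_i}{\Phi_w\,(q^{-\hv}|z|^2)^D\,\bar\Phi_wu_i}.
\]
By Proposition~\ref{conv} it converges for $|z|<q^{-1}$. The space
$u_i\otimes W^a$ generates $V_i\otimes W^a$. Root strings in degree $n$ have
length $O(\sqrt n)$, so the generators of $\UU$ have norm $e^{O(\sqrt n)}$
there. The convergence follows for all $u$.

We obtain an invariant Hermitian form $\ip{\Phi^*\cdot}{\Phi^*\cdot}$ on
$V_i\otimes W^a$. The subspace $u_i\otimes W^a$ is stable under all $e_m$.
By the triangular decomposition, an invariant form is therefore determined
by its restriction to this subspace. Since the subspace is irreducible under
$\UU_{(i)}$, the form is unique up to a scalar. Thus $\Phi^*$ can be
normalized to be an isometry. Its range projection is an intertwiner of
$\cH_{i+a}$, hence is $1$.

By uniqueness, $\bar\Phi^*$ is a multiple of a unitary operator on each
summand. The multiple has modulus $1$, because in the Hilbert--Schmidt norm
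$\sum_w\|\varrho_i^{1/2}\bar\Phi_w^*\|^2=\sum_w\|\Phi_w\varrho_{i+a}^{1/2}\|^2=1$.
\end{proof}

For any of these operators, write $\Phi^*(\theta)=z^D\Phi^*z^{-D}$. By
iteration we get unitary intertwiners
\[
\Phi^*_{\theta_n,\dots,\theta_1}:
\cH\otimes W_{\theta_n}\otimes\dots\otimes W_{\theta_1}\longrightarrow\cH
\qquad(\theta_1,\dots,\theta_n\in\R),
\]
and likewise with different modules $W^a$ as factors. Let
$\Rc(\theta-\theta'):W_{\theta'}\otimes W_\theta\to W_\theta\otimes W_{\theta'}$
be the unitary $R$-matrix. Since each $\cH_i$ is irreducible,
\begin{equation}\label{exch}
\Phi^*_{\theta',\theta}=\kappa\,\Phi^*_{\theta,\theta'}\Rc(\theta-\theta'),
\end{equation}
where $\kappa$ is a phase on each $\cH_i$. The same holds for two different
modules.

\subsection{Spectrum}

Let $\cF$ be the direct sum of the spaces of Hilbert--Schmidt operators on
the $\cH_i$, and put $\Omega_i=\varrho_i^{1/2}\in\cF$. The transfer matrix
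attached to $W^a$ is
\[
T_a(\theta)F=\sum_w\Phi_w^*(\theta)\,F\,\bar\Phi_w^*(\theta)\qquad(F\in\cF).
\]
For real $\theta$ it is unitary, by Proposition~\ref{unit}. If $A$ is a
bounded operator on $\cH_i$, then
\begin{equation}\label{shift}
T_a(\theta)(A\Omega_i)=\cE_\theta(A)\Omega_{i+a},\qquad
\cE_\theta(A)=\Phi^*(\theta)(A\otimes1)\Phi(\theta).
\end{equation}
By~\eqref{exch} all the $T_a(\theta)$ commute. The unitary group
$B(s)F=e^{i\ep sD}Fe^{-i\ep sD}$ satisfies
$B(s)T_a(\theta)B(-s)=T_a(\theta+s)$. We diagonalize the Fourier
coefficients of the $T_a(\theta)$ simultaneously, and write $\tau_a(\theta)$
for the value at a point of the joint spectrum. The index $a=r$ is omitted,
and $T=T(0)$.

\begin{prop}\label{blaschke}
Almost everywhere, $\tau_a$ is a meromorphic function on $\C$ with period
$\Pi$. It has modulus $1$ on $\R$, it is holomorphic for
$0\le\im\theta\le\hv$, and
\begin{gather}
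\tau_a(\theta+i\hv)\,\tau_{\bar a}(\theta)=1,\label{cross}\\
E_a(\theta):=-i\,\frac{\tau_a'(\theta)}{\tau_a(\theta)}
=\sum_{x+iy}\frac{v\sin vy}{\cosh v(\theta-x)-\cos vy}.\label{energy}
\end{gather}
The sum is over the zeros of $\tau_a$ with $0<y<\hv$. They are finite in
number modulo $\Pi$, and satisfy $1\le y\le\hv-1$.
\end{prop}

\begin{proof}
Let $F=|u\rangle\langle u'|$ with weight vectors $u,u'$. Up to constants and
powers of $z$, the summands of $T_a(\theta)F$ are the rank one operators
formed from $z^D\Phi_w^*u$ and $(q^{\hv}/\bar z)^D\Phi_w^*u'$. So
$T_a(\theta)F$ is holomorphic for $-1<\im\theta<\hv+1$. Since such $F$ span
a dense subspace, almost every $\tau_a$ is holomorphic there.

The operator $T_a$ preserves $\gh$-weights. When conjugating it by
$B(i\hv)$, we may therefore replace $q^{\hv D}$ by $\varrho^{1/2}$. This
gives
\[
T_a(\theta+i\hv)F=\sum_w\bar\Phi_w(\theta)F\Phi_w(\theta)=T_{\bar a}(\theta)^{-1}F
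\qquad(\theta\in\R),
\]
which is~\eqref{cross}. Thus $|\tau_a|=1$ on both edges of the strip
$0\le\im\theta\le\hv$, and $\tau_a$ continues to $\C$ by reflection. A zero
at distance less than $1$ from an edge would reflect to a pole in the domain
of holomorphy. Finally, $-\log|\tau_a|$ is the sum of the Green functions of
the strip at the zeros, because the difference is periodic, harmonic and
zero on the edges. In other words, $\tau_a$ is a product of the factors
\begin{equation}\label{factor}
\frac{\sinh\frac v2(\theta-x-iy)}{\sinh\frac v2(\theta-x+iy)},
\end{equation}
up to phases. This gives~\eqref{energy}.
\end{proof}

Each term of~\eqref{energy} is comparable to $e^{-v|\theta-x|}$ on the real
line, and so is each Green function far from its pole. We record three
consequences, for real $\theta$. All are uniform in $q$ and in the point of
the spectrum.
\begin{itemize}
\item[(a)] For fixed $0<y<\hv$, we have $E_a(\theta)\le-C\log|\tau_a(\theta+iy)|$.
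\item[(b)] For fixed $R$, if $E_a(\theta)$ is small enough, then
$|\tau_a(\theta+\zeta)-\tau_a(\theta)|\le CE_a(\theta)$ for complex
$|\zeta|\le R$.
\item[(c)] Let $I$ be an interval of length between $1$ and $2$. If $\tau$
has a zero with real part in $I$, then $\int_I|1-\tau|^2\,d\theta\ge C^{-1}$.
\end{itemize}
For (c), note that $E$ is the derivative of $\arg\tau$. On $I$ it is bounded
below, and it varies by a bounded factor.

\begin{lem}\label{cone}
Almost everywhere, $|\tau(\theta)^N-1|\le CE(\theta)$ for all real $\theta$.
\end{lem}

\begin{proof}
We may assume that $E(\theta)$ is small. Write $\approx$ for equality up to
$O(E(\theta))$, and call $a$ good if $E_a(\theta)\approx0$. Suppose $a$ is
good. By~\eqref{cross}, (a) and (b), the node $\bar a$ is good and
$\tau_a(\theta)\tau_{\bar a}(\theta)\approx1$. This settles the case
$r=\bar r$.

In the remaining cases take a pair $(a,b)$ from the list in
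Appendix~\ref{app:fus}. There is a surjection
$W^a_{\theta+i\alpha}\otimes W^b_\theta\to W^{a+b}_{\theta+i\beta}$ with
$|\alpha|<\hv$. We claim that
\begin{equation}\label{fuse}
\tau_a(\theta+i\alpha)\,\tau_b(\theta)=\tau_{a+b}(\theta+i\beta).
\end{equation}
Consider the matrix elements of $T_b(\theta)T_a(\theta')$ between
homogeneous operators of rank one. They are obtained by contracting matrix
elements of $\Phi^*_{\theta',\theta}$ with those of $\Phi_{\theta',\theta}$.
By Proposition~\ref{conv} this remains true for $\theta,\theta'$ in the
strip. Put $\theta'=\theta+i\alpha$. By uniqueness of intertwiners,
$\Phi^*_{\theta',\theta}$ is a multiple of the surjection followed by the
vertex operator $\Phi^*$ for $W^{a+b}$. Likewise $\Phi_{\theta',\theta}$
followed by the surjection is a multiple of the corresponding $\Phi$. So the
Fourier coefficients of $T_b(\theta)T_a(\theta+i\alpha)$ and of
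$T_{a+b}(\theta+i\beta)$ agree, up to one constant for each summand of
$\cF$. Applying them to $\Omega_i$ shows that the constants are $1$. This
proves~\eqref{fuse}.

Evaluate~\eqref{fuse} at a point where both arguments on the left lie inside
the strip. By (a) and (b), the node $a+b$ is good if and only if $a$ and $b$
are good. In that case $\tau_a(\theta)\tau_b(\theta)\approx\tau_{a+b}(\theta)$.
In type $A_{N-1}$ it follows that all nodes are good, that
$\tau_a\approx\tau_1^a$, and that $\tau_1^N\approx1$. In type $E_6$ we get
$\tau^3\approx1$. For the spin nodes of $D_n$ with $n$ odd, we get
$\tau^2\approx\tau_1$ and $\tau_1^2\approx1$.
\end{proof}

\begin{lem}\label{vac}
The subspace $\cF_0\subset\cF$ on which $\tau$ is constant is spanned by the
$\Omega_i$.
\end{lem}

\begin{proof}
We first show that the modes of $\Phi^*$ generate $V_i$ from the highest
weight vectors, as in~\cite[\S2.1]{JKKMP}. Take the span of the Fourier
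coefficients of $\Phi^*_{w_1}(\theta_1)\cdots\Phi^*_{w_n}(\theta_n)u_j$,
where $j+nr=i$. It is stable under $\UU_{(j)}$. It increases with $n$,
because $u_j$ is a Fourier coefficient of some $\Phi_w^*(\theta)u_{j+\bar r}$.
As $n$ varies, $j$ takes at least two values infinitely often. So the union
is stable under $\UU$, and equals $V_i$. The same holds for $\bar\Phi^*$.

The space $\cF_0$ is stable under $T^{\pm1}$, under $B(s)$ and under the
torus, and these commute on it. It therefore suffices to consider
$F\in\cF_0$ of a definite affine weight. All the $F_n=T^nF$ have this
weight, and
\[
\Phi_w(\theta)F_{n+1}=F_n\bar\Phi_w^*(\theta),\qquad
F_{n+1}^*\Phi_w^*(\theta)=\bar\Phi_w(\theta)F_n^* .
\]
If the weight is not zero, then either all $F_n$ or all $F_n^*$ annihilate
the $u_i$. If it is zero, subtract a combination of the $\Omega_i$ so that
$Fu_i=0$ for all $i$. The matrix elements of the first relation between
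highest weight vectors then give $F_nu_i=0$ for all $n$. In each case the
two relations and the first paragraph imply $F=0$.
\end{proof}

\subsection{The Trace State}

Number the factors of $W^{\otimes n}$ from right to left. For an operator
$A$ on $W^{\otimes n}$ set
\[
\pi_{\theta_n,\dots,\theta_1}(A)=
\Phi^*_{\theta_n,\dots,\theta_1}(1\otimes A)\Phi_{\theta_n,\dots,\theta_1},
\qquad \pi=\pi_{0,\dots,0}.
\]
Let $\Omega^q$ be the normalized sum of the $\Omega_i$ over the subgroup of
$\Sigma$ generated by $r$. Define $\omega_q(A)=\ip{\Omega^q}{\pi(A)\Omega^q}$.
We have $\pi(1\otimes A)=\pi(A)$, and
$T\pi(A)\Omega^q=\pi(A\otimes1)\Omega^q$ by~\eqref{shift}. Hence $\omega_q$
extends to a translation invariant state of the chain $\Z$, and $T$
implements the translation. Put
\[
h^q(\theta)=-i\Rc(\theta)^{-1}\Rc'(\theta),\qquad h^q=h^q(0).
\]
Let $H^q\ge0$ be the operator on $\cF$ with spectral value $E(0)$.

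\begin{prop}\label{local}
Let $A$ be a local operator. If it acts trivially on the first site, then
$H^q\pi(A)\Omega^q=\pi([\sum_xh^q_x,A])\Omega^q$. In general,
\begin{equation}\label{decay}
\|(1-T(\theta))\pi(A)\Omega^q\|\le\frac{C_A}{1+|\theta|}\qquad(\theta\in\R).
\end{equation}
The set of $\tau$ having a zero $x+iy$ with $|x|\ge R$ has mass at most
$C_A/R$ for the spectral measure of $\pi(A)\Omega^q$. The constant $C_A$
depends only on the norm and the support of $A$.
\end{prop}

\begin{proof}
Let $\mathbf R(\theta):W^{\otimes n}\otimes W_\theta\to W_\theta\otimes W^{\otimes n}$
be the product of $n$ matrices $\Rc(\theta)$. By~\eqref{exch},
\[
\cE_\theta\pi(A)=\pi_{\theta,0,\dots,0}
\bigl(\mathbf R(\theta)(A\otimes1)\mathbf R(\theta)^{-1}\bigr),\qquad
\pi(A)=\pi_{\theta,0,\dots,0}(1\otimes A).
\]
Choose $n$ so large that $A$ is trivial on the $n$-th site. Then
$\pi_{\theta,0,\dots,0}(A\otimes1)$ does not depend on $\theta$.
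Differentiation at $\theta=0$ gives the first assertion for $A\otimes1$.
By~\eqref{Rest}, $\mathbf R(\theta)$ differs from the cyclic permutation by
$O((1+|\theta|)^{-1})$. This gives~\eqref{decay}. For the last assertion,
integrate the square of~\eqref{decay} over $|\theta|\ge R-2$ and use (c).
\end{proof}

In particular, $\omega_q$ is a ground state for the interaction $h^q$.

\section{Sum Rules}\label{sec:sum}

\subsection{The Isotropic Limit}

The character of $V_i$ does not depend on $q$. Its modular
transformation~\cite[Ch.~13]{Kac} gives
\begin{equation}\label{char}
\tr_{V_i}e^{-\beta D+Y}=a_i\exp\Bigl(\frac{\pi^2c}{6\beta}
+\frac{\ell\,(Y,Y)}{2\beta}+b_i\beta\Bigr)\bigl(1+O(e^{-1/C\ep})\bigr),
\end{equation}
with constants $a_i>0$ and $b_i$. The estimate is uniform for complex
$\beta$ and $Y\in\gh$ with $|\beta-2\hv\ep|\le\ep$ and $Y=O(\ep)$. The
density matrix $\varrho_i$ corresponds to $\beta=2\hv\ep$ and
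$Y=2\ep\bar\rho$. Take $X=X^*\in\gh$ with $(X,X)=1$. By Cauchy's estimates
we may differentiate~\eqref{char} twice. The variances in the state
$\varrho_i$ satisfy
\begin{equation}\label{var}
\frac{\operatorname{Var}(X)}{\Pi}\longrightarrow M_1=\frac{v\,\ell}{4\pi^2},\qquad
\frac{\operatorname{Var}(\ep D)}{\Pi}\longrightarrow M_2=\frac{v^3c}{48\pi^2}
\qquad(q\to1).
\end{equation}

From now on $\omega$ is any limit point of the states $\omega_q$ as $q\to1$.
Since $h^q\to h$, it is a translation invariant ground state for $h$. Let
$(\cK,\Omega)$ be its GNS representation. Let $H\ge0$ be the Hamiltonian on
$\cK$, with $H\Omega=0$. Write the translation $x\mapsto x+1$ as $e^{iP}$,
with $-\pi<P\le\pi$.

For local $A$, the joint spectral measure of $(T,H^q)$ in $\pi(A)\Omega^q$
converges weakly to that of $(e^{iP},H)$ in $A\Omega$, along the sequence
defining $\omega$. Indeed, by Proposition~\ref{local} the moments are
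expectations of local operators. They determine the measure, since an
$n$-fold commutator of $A$ with $\sum_x h_x$ has norm at most $C^nn!$.

\begin{prop}\label{pure}
The state $\omega$ is pure and $G$-invariant. The only translation invariant
vectors in $\cK$ are the multiples of $\Omega$.
\end{prop}

\begin{proof}
If $\tau$ is not constant and $E(0)$ is small, then its zeros are far from
$0$. By Proposition~\ref{local}, the spectral mass of $\{0<H^q<\delta\}$ in
$\pi(A)\Omega^q$ tends to $0$ with $\delta$, uniformly in $q$. The kernel of
$H^q$ is $\cF_0$. By Lemma~\ref{vac} and~\eqref{decay} at $\theta=\Pi/2$, the
component of $\pi(A)\Omega^q$ in $\cF_0$ is $\omega_q(A)\Omega^q+O(\ep)$.
Hence $\ker H=\C\Omega$. A ground state with this property is pure, and a
pure translation invariant state is ergodic~\cite[\S\S4.3, 5.3]{BrR}.

Let $m\ne0$, and let $A$ act on $n$ sites. Write $e_m^{(n)},t_m^{(n)}$ for
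the action on $W^{\otimes n}$. Then
$[e_m,\pi(A)]=t_m\pi(A')$ with $A'=(t_m^{(n)})^{-1}[e_m^{(n)},A]$. Since
$\varrho t_m$ commutes with $e_m$, we get $\tr(\varrho_it_m^2\pi(A'))=0$.
By~\eqref{char}, $\|(t_m^2-1)\Omega_i\|\to0$. Hence
$\omega([e_m^{(n)},A])=0$. These relations and their adjoints give the
$G$-invariance.
\end{proof}

\subsection{Spectral Measures}

Let $\mathcal B$ be the set of functions $\sigma$ with the following
properties. Up to a phase, $\sigma$ is a finite non-empty product of
factors~\eqref{factor} with $1\le y\le\hv-1$. It satisfies
$\sigma(\pm\infty)=1$. With $E=-i\sigma'/\sigma>0$, it satisfies the
inequality of Lemma~\ref{cone}. Let $n(\sigma)\ge1$ be the winding number of
$\sigma$ along $\R$. With $X$ as above, set
\[
\eta_1=X_0\Omega,\qquad \eta_2=(h_0-\omega(h_0))\Omega .
\]

\begin{prop}\label{spec}
For $k=1,2$ there is a measure $\nu_k$ on $\mathcal B$, of total mass $M_k$
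and with $\int n(\sigma)\,d\nu_k<\infty$, which has the following property.
The joint spectral measure of $(e^{iP},H)$ in $\eta_k$ is the image of
\[
|1-\sigma(s)|^{2k}\,\nu_k(d\sigma)\,ds\qquad(s\in\R)
\]
under the map $(\sigma,s)\mapsto(\sigma(s),E(s))$.
\end{prop}

\begin{proof}
Let $\xi\in\cF$ be the component orthogonal to $\cF_0$ of $X\Omega^q$ if
$k=1$, and of $\ep D\Omega^q$ if $k=2$. It is fixed by $B(s)$. By
Lemma~\ref{vac} and~\eqref{var}, $\|\xi\|^2/\Pi\to M_k$. We claim that,
modulo $\cF_0$,
\begin{align}
(1-T)\,X\Omega^q&\equiv\pi(X)\Omega^q,\label{dX}\\
(1-T)(1-T(\theta))\,\ep D\Omega^q&\equiv\pi_{0,\theta}(h^q(\theta))\Omega^q.\label{dD}
\end{align}
The first formula is the derivative of $e^{isX}=\cE_0(e^{isX})\pi(e^{isX})$.
For the second, put
\[
\Gamma(s)=e^{i\ep sD}\cE_\theta(e^{-i\ep sD})=\Phi^*(\theta+s)\Phi(\theta).
\]
By~\eqref{exch}, we have
$\cE_0(\Gamma(s))=\Gamma(s)\,\pi_{0,\theta}(\Rc(\theta+s)^{-1}\Rc(\theta))$
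up to a phase on each $\cH_i$. Apply this to $\Omega^q$ and differentiate at
$s=0$ to get~\eqref{dD}.

Combine \eqref{dX} with \eqref{decay}, and \eqref{dD} with \eqref{Rest}.
Using the invariance under $B(s)$, we find in both cases
\begin{equation}\label{two}
\|(1-T(\theta))(1-T(\theta'))\xi\|\le\frac{C}{1+|\theta-\theta'|}.
\end{equation}
Let $\mu$ be the spectral measure of $\xi$. It is carried by non-constant
functions $\tau$, and is invariant under shifts of $\theta$. Divide the
circle into intervals of length between $1$ and $2$. By (c)
and~\eqref{two}, the set of $\tau$ with zeros above two given intervals at
distance $R$ has measure at most $C(1+R)^{-2}$. Summing over the pairs of
intervals gives
\begin{equation}\label{diam}
\mu\{\text{the real parts of the zeros of $\tau$ have diameter}\ge R\}\le C\,\Pi/R .
\end{equation}

Discard the $\tau$ for which this diameter is at least $\Pi/4$. They have
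mass $O(1)$. Every other $\tau$ is uniquely of the form $\sigma(\cdot+s)$,
where the real parts of the zeros of $\sigma$ lie in $[0,\Pi/4)$ and include
$0$. By shift invariance $\mu=\nu^q(d\sigma)\,ds$ on this set, and the total
mass of $\nu^q$ tends to $M_k$.

We show that the measures $\nu^q$ are tight. By~\eqref{diam}, the diameter
exceeds $R$ only on a set of $\nu^q$-mass $C/R$. Put $\eta^q=(1-T)^k\xi$.
Modulo $\cF_0$ it equals $\pi(X)\Omega^q$ or $\pi(h^q)\Omega^q$, so its
energy is bounded. Since $E\,ds=d\arg\sigma$, we get
\[
C\ge\ip{\eta^q}{H^q\eta^q}\ge\int\nu^q(d\sigma)\oint|1-\sigma|^{2k}E\,ds
\ge\int n(\sigma)\,d\nu^q .
\]
Each zero contributes $2(\pi-vy)\ge2v$ to $2\pi n(\sigma)$. So the number of
zeros is tight as well. Finally, for $-1\le s\le0$ the function
$\sigma(\cdot+s)$ has a zero above $[0,1]$. Hence (c) and~\eqref{two} give
\[
\int\nu^q(d\sigma)\int_{-1}^0|1-\sigma(\Pi/2+s)|^2\,ds\le C\,\Pi^{-2}.
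\]

We may therefore pass to a subsequence along which $\nu^q$ converges weakly
to a measure $\nu_k$ of mass $M_k$ on finite products of the
factors~\eqref{factor}. The last estimate gives $\sigma(\pm\infty)=1$. The
inequality of Lemma~\ref{cone} and the bound on $\int n(\sigma)$ pass to the
limit.

It remains to identify the limit of the spectral measure
$|1-\tau(0)|^{2k}\mu$ of $\eta^q$. On the set where all zeros of $\tau$ lie
above $[-R,R]$, the variable $s$ is bounded, and the weak convergence of
$\nu^q$ applies. The complement has mass at most $C/R$ by
Proposition~\ref{local}. Let $q\to1$ and then $R\to\infty$.
\end{proof}

\subsection{Two-Point Functions}

For $\varphi\in C_c^\infty(\R)$ put $\hat\varphi(p)=\int\varphi(x)e^{ipx}dx$
and $\varphi_L(P)=\sum_x\varphi(x/L)e^{iPx}$. Then
$\varphi_L(p/L)/L\to\hat\varphi(p)$, and
$|\varphi_L(P)|\le C_nL(1+L|P|)^{-n}$ for all $n$ and $|P|\le\pi$.

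Define the lattice current by $j_x(X)=[h_x,X_{x+1}]$. For
$f\in C_c^\infty(\R,\g)$ set
\[
S(f)=\sum_xf(x/L)_x,\qquad j(f)=\sum_xj_x(f(x/L)).
\]
Fix an even $\chi\in C_c^\infty(\R)$ with $0\le\chi\le1$ and $\chi=1$ on
$[-1,1]$. Let $j^\delta=\chi(\ad H/\delta)j$ be the corresponding time
average of $j$, so that $j^\delta(f)\Omega=\chi(H/\delta)j(f)\Omega$.

\begin{prop}\label{twopt}
\textup{(i)} The joint spectral measure of $(LP,LH)$ in
$L^{k-1}\varphi_L(P)\eta_k$ converges weakly to the measure
$v^{-1}M_k|p|^{2k-1}|\hat\varphi(p)|^2\,dp$, placed on the curve $(p,v|p|)$.

\textup{(ii)} We have
\[
\lim_{\delta\to0}\limsup_{L\to\infty}
\bigl\|(1+LH)^{-1/2}\bigl(j^\delta(f)\Omega-iv\sgn(P)S(f)\Omega\bigr)\bigr\|=0 .
\]
\end{prop}

\begin{proof}
Use Proposition~\ref{spec} and write $\sigma(s)=e^{iP}$. The region
$|P|>\pi/N$ is negligible, because $\varphi_L$ decays rapidly there. In the
remaining region $|P|\le CE$, by the definition of $\mathcal B$. As $s$ runs
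over $\R$, the point $e^{iP}$ runs $n(\sigma)$ times around the circle, and
$ds=dP/E$.

In (i), the integral over $s$ is therefore at most
\[
Cn(\sigma)L^{2k-2}\int|\varphi_L(P)|^2|P|^{2k-1}\,dP\le Cn(\sigma).
\]
By dominated convergence we may fix $\sigma$. Each of the finitely many
points $s\in\R$ with $\sigma(s)=1$ contributes $O(1/L)$. As
$s\to\pm\infty$, $E(s)$ is asymptotic to a multiple of $e^{-v|s|}$. Hence
$P\to0$ with sign $\mp$, and $E/|P|\to v$. These two ends give the stated
limit.

In (ii) we may take $f=\varphi X$, by $G$-invariance. We have
$[H,X_1]=j_0(X)-j_1(X)$ and $\omega(j_0(X))=0$. By Proposition~\ref{pure},
\[
j_0(X)\Omega=e^{iP}(1-e^{iP})^{-1}H\eta_1 .
\]
The square of the norm in question is thus
\[
\int\nu_1(d\sigma)\int ds\,\frac{|\varphi_L(P)|^2}{1+LE}\,
\bigl|\chi(E/\delta)Ee^{iP}-iv\sgn(P)(1-e^{iP})\bigr|^2 .
\]
The integrand is at most $C|\varphi_L(P)|^2E/L$, so the inner integral is at
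most $Cn(\sigma)$. Fix $\sigma$ again. The two ends contribute nothing in
the limit, since $E/|P|\to v$ there. A point $s$ with $\sigma(s)=1$
contributes $\chi(E(s)/\delta)^2\int|\hat\varphi|^2$, which vanishes for
small $\delta$.
\end{proof}

\section{Currents}\label{sec:cur}

Integrability is not used again. We rely only on Propositions~\ref{pure}
and~\ref{twopt}. In this section test functions take values in $\gk$, so
that $S(f)$ is anti-Hermitian, while $j(f)$ and $j^\delta(f)$ are Hermitian.

\subsection{Gauge Transformations}

Let $\cG$ be the group of smooth maps $g:\R\to G$ equal to $1$ outside a
compact set. Since $G$ is simply connected, $\cG$ is connected. It is
generated by the elements $e^{\varphi X}$, with $\varphi$ real and
$X\in\gk$. Put $f^g=\Ad_g^{-1}f$, so that $S(f)U(g)=U(g)S(f^g)$.

For $U=U(e^{\varphi X})$, the operator $U^{-1}HU+UHU^{-1}-2H$ has norm
$O(1/L)$, because $h$ is $G$-invariant and the first order terms cancel. The
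double commutator of $H$ with $S(\varphi X)$ also has norm $O(1/L)$. Since
$H\ge0$, we obtain for all $g$ and $f$
\begin{equation}\label{enb}
U(g)^{-1}(1+LH)U(g)\le C_g(1+LH),\qquad
\ip{S(f)\Omega}{LH\,S(f)\Omega}\le C_f .
\end{equation}

Call an operator \emph{almost local} if it can be approximated by operators
on $[-R,R]$ with an error $O(R^{-n})$ for every $n$. By the Lieb--Robinson
bound~\cite{LR}, the time average of a local operator with a rapidly
decreasing weight is almost local. This applies to $j_0^\delta(X)$. It also
applies to $j_0^+(X)=\chi_+(\ad H/\delta)j_0(X)$, where $\chi_+=1-\chi$ on
the positive axis and $\chi_+=0$ on the negative axis. Indeed, we may first
apply $1+(\ad H/\delta)^2$, which preserves locality, and then the
multiplier $\chi_+(t)/(1+t^2)$.

\begin{lem}\label{gauge}
Let $X\mapsto b_0(X)$ be a $G$-equivariant linear map from $\g$ to the
almost local operators. Let $b_x$ be its translates, and
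$b(f)=\sum_xb_x(f(x/L))$. There is a constant $\kappa(b)$ such that, as
$L\to\infty$,
\begin{gather}
b(f)U(g)\Omega-U(g)b(f^g)\Omega
=\kappa(b)\int\ip{f}{g'g^{-1}}\,dx\;U(g)\Omega+o(1),\label{g1}\\
\omega([b(f),S(f_1)])=\kappa(b)\int\ip{f}{f_1'}\,dx+o(1).\label{g2}
\end{gather}
There is also a constant $\kappa_0$ such that, with $A=g^{-1}g'$,
\begin{equation}\label{g3}
LH\,U(g)\Omega=U(g)\Bigl(j(A)+\kappa_0\int\ip AA\,dx\Bigr)\Omega+o(1).
\end{equation}
The errors in~\eqref{g1} and~\eqref{g3} tend to zero in norm.
\end{lem}

\begin{proof}
Put $d_0(X,Y)=[b_0(X),\sum_yyY_y]$. Expanding $g$ around $x/L$ gives, in
operator norm,
\[
U(g)^{-1}b_x(f(x/L))U(g)=b_x(f^g(x/L))
+L^{-1}d_x\bigl(f^g(x/L),A(x/L)\bigr)+O(L^{-2}).
\]
Sum over the $O(L)$ relevant sites and apply the result to $\Omega$. By
Proposition~\ref{pure} and the mean ergodic theorem, $d_x$ may be replaced
by its expectation. By $G$-invariance $\omega(d_0(X,Y))=\kappa(b)\ip XY$ on
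$\gk$. This proves~\eqref{g1}. The same expansion for the commutator gives
\eqref{g2}, because $\omega(b_0(X))=0$. For~\eqref{g3}, expand
$U(g)^{-1}h_xU(g)$ to second order in $1/L$, and treat the second order
terms by the ergodic theorem in the same way.
\end{proof}

\subsection{Ward Identity}

Fix a sequence $L\to\infty$ and a free ultrafilter on it. Let $\tilde\cK$ be
the Hilbert space of bounded sequences in $\cK$ modulo null sequences, with
inner products given by limits along the ultrafilter. The $U(g)$ define a
unitary representation $\tilde U$ of $\cG$ on $\tilde\cK$. Put
\[
F(g)=\ip{\Omega}{\tilde U(g)\Omega},\qquad s(f)=\bigl(S(f)\Omega\bigr)_L\in\tilde\cK .
\]
Proposition~\ref{twopt}(i) and $G$-invariance give
\begin{equation}\label{norm}
\|s(f)\|^2=\frac{\ell}{4\pi^2}\int|p|\,\ip{\hat f(p)}{\hat f(p)}\,dp .
\end{equation}
So $s$ extends continuously to the Sobolev space $\cS$ of maps $\R\to\gk$
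with $f,f'\in L^2$. Let $\Q$ be the Hilbert transform on $\cS$, with Fourier
multiplier $i\sgn p$. By Proposition~\ref{twopt}(i), the class of
$i\sgn(P)S(f)\Omega$ is $s(\Q f)$. Part (ii) then has the following meaning.
If $\Psi=(\Psi_L)$ and $\ip{\Psi_L}{(1+LH)\Psi_L}$ is bounded, then
\begin{equation}\label{repl}
\lim_{\delta\to0}\lim_L\ip{\Psi_L}{j^\delta(f)\Omega}=v\ip{\Psi}{s(\Q f)}.
\end{equation}

\begin{prop}\label{ward}
For $g\in\cG$ and $f\in\cS$,
\begin{equation}\label{W}
\bigl\langle s\bigl(\Q f+\Ad_g\Q\Ad_g^{-1}f\bigr),\tilde U(g)\Omega\bigr\rangle
=\frac{\ell}{\pi}\,F(g)\int\ip{f}{g'g^{-1}}\,dx .
\end{equation}
\end{prop}

\begin{proof}
By continuity we may assume that $f$ is smooth with compact support. Take
$b=j^\delta$ in~\eqref{g2}. By~\eqref{enb}, \eqref{repl} and~\eqref{norm},
the left hand side tends to
\[
2v\ip{s(\Q f)}{s(f_1)}=\frac{v\ell}{\pi}\int\ip f{f_1'}\,dx .
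\]
Hence $\kappa(j^\delta)\to v\ell/\pi$ as $\delta\to0$. Now take the inner
product of~\eqref{g1} with $\Omega$, and apply~\eqref{repl} to
$\Psi_L=U(g)^{\pm1}\Omega$. We get
\[
\ip{s(\Q f)}{\tilde U(g)\Omega}-\ip{\tilde U(g)^{-1}\Omega}{s(\Q f^g)}
=\frac\ell\pi F(g)\int\ip f{g'g^{-1}}\,dx .
\]
Finally, $S(f_1)U(g)=U(g)S(f_1^g)$ implies
$\ip{\tilde U(g)^{-1}\Omega}{s(f_1^g)}=-\ip{s(f_1)}{\tilde U(g)\Omega}$ for
all $f_1\in\cS$. Take $f_1=\Ad_g\Q f^g$.
\end{proof}

Let $\cK_\infty,U_\infty,\Omega_\infty,H_\infty,s_\infty$ be the objects of
the WZW model, as in Appendix~\ref{app:W}. They satisfy~\eqref{norm}
and~\eqref{W} as well.

\begin{prop}\label{iso}
There is an isometry $\iota:\cK_\infty\to\tilde\cK$ such that
$\iota\Omega_\infty=\Omega$, $\iota U_\infty(g)=\tilde U(g)\iota$ and
$\iota s_\infty(f)=s(f)$.
\end{prop}

\begin{proof}
Let $g_t=g_1e^{tf}g_2$. The vectors $U(g_t)\Omega$ are Lipschitz in $t$ with
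constant $\|S(f^{g_2})\Omega\|$, which is bounded in $L$. So the derivatives
of $\omega(U(g_t))$ are equicontinuous, and in the limit
\begin{equation}\label{der}
\frac d{dt}F(g_t)=-\ip{s(\Ad_{g_1}f)}{\tilde U(g_t)\Omega}.
\end{equation}

Now let $g=e^{t_1f_1}\cdots e^{t_nf_n}$. For small $t$ the operator
$\Q+\Ad_g\Q\Ad_g^{-1}$ is close to $2\Q$, and is therefore invertible on
$\cS$. Equations \eqref{W} and \eqref{der} then give
$\partial F/\partial t_m=a_m(t)F$, with analytic coefficients $a_m$. The
same equations hold for
$F_\infty(g)=\ip{\Omega_\infty}{U_\infty(g)\Omega_\infty}$. Hence $F$ and
$F_\infty$ are analytic and equal for small $t$.

In particular, the positive definite function $F(e^{tf})$ is analytic near
$0$. This implies that the vector $\tilde U(e^{tf})\Omega$ is real analytic
on all of $\R$. Since $g_1e^{tf}g_2=g_1g_2e^{tf^{g_2}}$, the function
$F(e^{t_1f_1}\cdots e^{t_nf_n})$ is real analytic in each $t_m$ separately.
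So is $F_\infty$. Therefore $F=F_\infty$ on $\cG$.

By Lemma~\ref{core} the vector $\Omega_\infty$ is cyclic, so this equality
defines $\iota$. By~\eqref{der}, $\iota s_\infty(f)$ is the orthogonal
projection of $s(f)$ onto the range of $\iota$. The two vectors have the
same norm, hence they are equal.
\end{proof}

\subsection{Time Evolution}

Call $\Psi\in\tilde\cK$ of \emph{bounded energy} if it is represented by
vectors $\Psi_L$ in the spectral subspaces $LH\le R$, for some fixed $R$. On
the closure of these vectors, $e^{itLH}$ defines a strongly continuous group
$e^{it\tilde H}$. The vectors of bounded energy form a core for $\tilde H$.
By~\eqref{enb}, their closure contains the range of $\iota$.

\begin{prop}\label{dyn}
We have $e^{it\tilde H}\iota=\iota\,e^{itH_\infty}$.
\end{prop}

\begin{proof}
Let $\Psi$ be of bounded energy, and take the inner product of~\eqref{g3}
with $\Psi_L$. Since $H\ge0$, we have
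$j(A)\Omega=j^\delta(A)\Omega+j^+(A)\Omega$. Put $f=g'g^{-1}$, so that
$f^g=A$. The operator $j^+(f)^*$ lowers the energy by at least $\delta$, and
so it annihilates $\Psi_L$ for large $L$. Hence~\eqref{g1} gives
\[
\ip{\Psi_L}{U(g)j^+(A)\Omega}
=-\kappa(j^+)\int\ip AA\,dx\;\ip{\Psi_L}{U(g)\Omega}+o(1).
\]
To the term with $j^\delta$ we apply~\eqref{repl} for the vectors
$U(g)^{-1}\Psi_L$. This is allowed by~\eqref{enb}. As $\delta\to0$ all other
terms converge, so $\kappa_0-\kappa(j^+)$ tends to a constant $\kappa_1$. We
obtain
\[
\ip{\tilde H\Psi}{\tilde U(g)\Omega}
=\Bigl\langle\Psi,\tilde U(g)\Bigl(v\,s(\Q A)+\kappa_1\int\ip AA\,dx\;\Omega\Bigr)\Bigr\rangle .
\]
Thus $\tilde U(g)\Omega$ lies in the domain of $\tilde H$, and its image is
the vector on the right. By~\eqref{B2} the same formula holds for $H_\infty$,
with some constant in place of $\kappa_1$. The two constants agree, as we
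see by taking $\Psi$ to be the vacuum. So $\tilde H\iota=\iota H_\infty$ on
the span of the $U_\infty(g)\Omega_\infty$. By Lemma~\ref{core} this span is
a core. Hence $\iota$ intertwines the resolvents, and so the two groups.
\end{proof}

The sequence and the ultrafilter were arbitrary, so the limits exist in the
ordinary sense. Propositions~\ref{pure}, \ref{iso}, \ref{dyn}
and~\ref{twopt}(i) now combine into the following statement.

\begin{thm}\label{thm}
Let $\varpi_r$ be a cominuscule weight of $G$ and let $\ell\ge1$. Consider
the chain with site module of highest weight $\ell\varpi_r$ and
interaction~\eqref{ham}. Let $\omega$ be any limit point of the states
$\omega_q$ as $q\to1$. Then $\omega$ is a pure ground state, invariant under
translations and under $G$. With $v$ and $c$ as in~\eqref{vc}, the following
hold.
\begin{itemize}
\item[\textup{(i)}] For all $g_0,\dots,g_n\in\cG$ and $t_1,\dots,t_n\in\R$,
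the limit~\eqref{main} holds, with the level-$\ell$ WZW model of velocity
$v$ on the right hand side. In particular, if $\pi_\ell$ is the level-$\ell$
vacuum representation of the loop group, then
\[
\lim_{L\to\infty}\omega\Bigl(\bigotimes_xg(x/L)\Bigr)
=|\langle0|\pi_\ell(g)|0\rangle|^2 .
\]
\item[\textup{(ii)}] For $\varphi\in C_c^\infty(\R)$, the energy density
$\Theta(\varphi)=L\sum_x\varphi(x/L)(h_x-\omega(h_x))$ satisfies
\[
\lim_{L\to\infty}\ip{\Theta(\varphi)\Omega}{e^{itLH}\Theta(\varphi)\Omega}
=\frac{v^2c}{48\pi^2}\int|p|^3|\hat\varphi(p)|^2e^{itv|p|}\,dp .
\]
\end{itemize}
\end{thm}

\noindent\textsl{Remark.}\quad
The right hand side of (ii) is the two-point function of the energy density
in a conformal field theory with central charge $c$. Thus the central charge
of the whole chain equals the Sugawara value for the currents found in (i).

\appendix

\section{$R$-matrices}\label{app:R}

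We collect the facts about finite-dimensional modules and intertwiners which
are used in Section~\ref{sec:T}.

\subsection{The Modules $W^a$}

For $a\in\Sigma\setminus\{0\}$, the irreducible $U_q(\g)$-module with
highest weight $\ell\varpi_a$ extends to a $\UU$-module~\cite{Ch}. This is
the Kirillov--Reshetikhin module, and the extension is unique up to the
spectral parameter. It is the subquotient containing the highest weight
vector in a product of $\ell$ fundamental modules, whose parameters form a
geometric progression of ratio $q^2$. By uniqueness, $e_0$ can be rescaled
so that the module is unitary. We choose orthonormal bases in which the
generators are real and analytic at $q=1$. The sign of $e_0$ is fixed so
that the limit is the evaluation module at $1$. For each $i\in\Sigma$, the
module $W^a$ is irreducible under $\UU_{(i)}$, with highest weight
$\ell(\Lambda_{i+a}-\Lambda_i)$. Indeed, this weight is Weyl conjugate to
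$\ell\varpi_a$, and $\UU_{(i)}$ has the same root system as $\g$.

The product $W^a_{\theta'}\otimes W^b_\theta$ is generically irreducible.
The intertwiner $\Rc$ to the opposite product is normalized to fix the
product of highest weight vectors. It is rational in $z$, and it is unitary
for $|z|=1$ by Schur's lemma. The products $W^a\otimes W^b$ are multiplicity
free over $\g$~\cite{St}. For $a=b=r$, the tensor product graph
method~\cite{DGZ} gives
\[
\Rc(\theta)=\sum_\lambda R_\lambda\mathsf P^q_\lambda,\qquad
\frac{R_{\lambda'}}{R_\lambda}=\frac{1-q^dz}{z-q^d}\quad
(\lambda,\lambda'\text{ adjacent},\ d=d_{\lambda\lambda'}\ne0).
\]
The adjacency graph is connected. Adjacent components have opposite parity
under the flip of the two factors, and
$\mathsf P^q_\lambda=\mathsf P_\lambda+O(\ep)$. It follows that $\Rc(0)=1$,
that $h^q\to h$, and that for real $\theta$
\begin{equation}\label{Rest}
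\|\Rc(\theta)-\text{flip}\|+\|h^q(\theta)\|\le\frac C{1+|\theta|}.
\end{equation}

\subsection{Fusion}\label{app:fus}

A node with $r\ne\bar r$ occurs only in type $A$, in type $E_6$, and as a
spin node of $D_n$ with $n$ odd. We use the following pairs, in Bourbaki's
numbering.
\[
\begin{array}{l|c|c|c|c}
\text{type}&(a,b)&a+b&|\alpha|&\hv\\\hline
A_{n-1}&(1,b),\ 1\le b\le n-2&b+1&b+1&n\\
D_n,\ n\text{ odd}&(n,n),\ (n-1,n-1)&1&2n-4&2n-2\\
E_6&(1,1)&6&8&12
\end{array}
\]
In each case there is a surjection
$W^a_{\theta+i\alpha}\otimes W^b_\theta\to W^{a+b}_{\theta+i\beta}$, with
real $\alpha,\beta$ independent of $q$. For $\ell=1$ this is Dorey's
rule~\cite{CP}. For general $\ell$ it is read off from the tensor product
graph. The component $\lambda'=\ell\varpi_{a+b}$ occurs once in
$W^a\otimes W^b$, and exactly one other component $\lambda$ differs from it
by a root. This root is orthogonal to $\varpi_{a+b}$ and has height
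$|\alpha|-1$, so $d_{\lambda\lambda'}=|\alpha|$. The matrix elements of
$e_0,f_0$ from $\lambda$ to $\lambda'$ therefore vanish at one of the two
ratios $q^{\pm|\alpha|}$ of the spectral parameters.

\subsection{Two-Point Functions of Vertex Operators}

Let $M$ be a finite-dimensional $\UU$-module. By~\cite{DJO}, taking the
leading term identifies the intertwiners $V_j\to\widehat V_i\otimes M$ with
the vectors $w\in M$ of weight $\ell(\Lambda_j-\Lambda_i)$ such that
$e_mw=0$ for $m\ne i$ and $e_i^{\ell+1}w=0$. For $M=W^a$ and $j=i+a$ this
space has dimension one. For $M=W^a_{\theta'}\otimes W^b_\theta$ and
$j=i+a+b$ its dimension is at most one. Taking adjoints gives the same
statements for intertwiners $V_i\otimes M\to\widehat V_j$.

\begin{prop}\label{conv}
Let $\Phi^a,\Phi^b$ be vertex operators attached to $W^a,W^b$. The matrix
elements of $\Phi^bz^D\Phi^a$ converge for $|z|<q^{-\hv-2}$.
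\end{prop}

\begin{proof}
By the intertwining property it is enough to treat the matrix element
$\Psi(z)$ between highest weight vectors. It satisfies the quantum
Knizhnik--Zamolodchikov equation (\cite{FR}, \cite[Appendix~1]{IIJMNT})
\[
\Psi(pz)=R_{ab}(pz)\,K\,\Psi(z),\qquad p=q^{2(\ell+\hv)} .
\]
Here $K$ is a constant invertible matrix, and $R_{ab}$ is the image of the
universal $R$-matrix. The latter is holomorphic and invertible at $0$, and
meromorphic on $\C$~\cite{KS}. A power series solution converges near $0$,
and the equation continues it to any disc in which $R_{ab}(pz)^{-1}$ is
holomorphic. It thus suffices to show that no $R_{ab}^{\pm1}$ has a pole in
$|z|<q^{\hv+2\ell-2}$.

Consider first the normalized matrices $\Rc^{\pm1}$. For two fundamental
modules, their poles lie in an annulus whose radii have ratio
$q^{2\hv}$~\cite[\S6]{FM}. By fusion, the ratio for $W^a,W^b$ is
$q^{2(\hv+2\ell-2)}$. By unitarity the set of poles is invariant under
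$z\mapsto1/\bar z$. Hence there are none in the disc in question.

In this disc $R_{ab}$ is therefore a scalar meromorphic function times a
holomorphic invertible matrix. Suppose one of these scalar functions has a
zero or a pole there. Choose one, $z_0$, of least modulus among all pairs
$(a,b)$. By crossing symmetry, $R_{ab}(z)^{-1}$ is conjugate to a partial
transpose of $R_{\bar ab}(q^{\pm\hv}z)$, with a fixed sign. Applying this to
$(a,b)$ or to $(\bar a,b)$, we find a zero or a pole of the scalar function
for $(\bar a,b)$ at $q^{\hv}z_0$. This contradicts the choice of $z_0$.
\end{proof}

\section{The WZW model}\label{app:W}

We fix the notation for the limit theory; see~\cite{GW,PS} for the
construction. The Hilbert completion of the $\widehat\g$-module
$V(\ell\Lambda_0)$ carries a projective unitary representation $\pi_\ell$ of
the smooth loop group, and a compatible action of the M\"obius group. The
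vacuum $|0\rangle$ is a smooth vector. Identify $\R\cup\{\infty\}$ with the
circle by the Cayley transform, and let $\mathsf p\ge0$ generate the
translations of $\R$. Let $\cK_\infty$ be the tensor product of this Hilbert
space with its complex conjugate, and set
\[
U_\infty(g)=\pi_\ell(g)\otimes\overline{\pi_\ell(g)},\quad
\Omega_\infty=|0\rangle\otimes\overline{|0\rangle},\quad
H_\infty=v(\mathsf p\otimes1+1\otimes\bar{\mathsf p}).
\]
Let $J$ and $\bar J$ be the two chiral currents, which create positive and
negative momenta respectively. The generator of $U_\infty$ is
$S_\infty=J+\bar J$. Put $j_\infty=iv(J-\bar J)$ and
$s_\infty(f)=S_\infty(f)\Omega_\infty$. Then $s_\infty$
satisfies~\eqref{norm}, and $j_\infty(f)\Omega_\infty=v\,s_\infty(\Q f)$.
With $A=g^{-1}g'$, the adjoint action of the loop group reads
\begin{align}
U_\infty(g)^{-1}j_\infty(f)U_\infty(g)
&=j_\infty(f^g)+\text{const}\int\ip f{g'g^{-1}}\,dx,\label{B1}\\
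U_\infty(g)^{-1}H_\infty U_\infty(g)
&=H_\infty+j_\infty(A)+\text{const}\int\ip AA\,dx.\label{B2}
\end{align}
The identity~\eqref{W} follows from~\eqref{B1} and~\eqref{norm}, exactly as
in the proof of Proposition~\ref{ward}.

\begin{lem}\label{core}
The span of the $U_\infty(g)\Omega_\infty$, $g\in\cG$, is dense in
$\cK_\infty$ and is a core for $H_\infty$.
\end{lem}

\begin{proof}
Let $\cS^\infty$ be the space of maps $\R\to\g$ with all derivatives in
$L^2$. It is closed under brackets, and under the splitting into positive
and negative frequencies. Vacuum expectations of products of currents are
computed by these two operations, so they are continuous on $\cS^\infty$.
Hence products of the $J(f),\bar J(f)$ with $f\in\cS^\infty$ can be applied
to $\Omega_\infty$. The span of the resulting vectors is dense, by the
Reeh--Schlieder property. It lies in the domain of $H_\infty$ and is
invariant under $e^{itH_\infty}$. So it is a core.

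Suppose $\hat f$ is supported on a half-line. Then one of $J(f),\bar J(f)$
annihilates $\Omega_\infty$, and so does not increase the number of factors.
The other differs from $S_\infty(f)$ by this operator. By induction on the
number of factors, the core is spanned by the vectors
$S_\infty(f_1)\cdots S_\infty(f_n)\Omega_\infty$. By continuity and linearity
it suffices to take $f_m\in C_c^\infty(\R,\gk)$. These vectors are the
derivatives at $0$ of $U_\infty(e^{t_1f_1}\cdots e^{t_nf_n})\Omega_\infty$.
By~\eqref{B2}, this function is smooth in the graph norm of $H_\infty$.
\end{proof}

\end{document}
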